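# Full exceptional collections on quiver moduli spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every projective fine moduli space of stable representations of an acyclic quiver has a full exceptional collection. The collection is obtained by mutating tautological bundles along the braid traced by the solutions of a system of Bethe equations. The main step is a Hartogs-type argument showing that these mutations have no monodromy.

## 1. Introduction

We work over ℂ. Let Q be a finite quiver without oriented cycles, and let d be a dimension vector with gcd(d_i)=1. Let V be the space of representations of dimension d, and put G=(∏GL(d_i))/𝔾_m. Let χ be a character of G for which every semistable point of V is stable. Then X=V^{ss}/G is a smooth projective fine moduli space [Ki].

**Theorem.** *D^b(X) has a full exceptional collection.*

This covers all coprime Kronecker moduli spaces and all coprime moduli spaces of configurations of subspaces. It also covers all smooth models of acyclic quivers, for every dimension vector and stability. These are the spaces whose Chow groups form the modules over the semistable Hall algebra studied by Franzen [F].

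**Previous results.** The Chow ring of X is tautologically generated and equals its cohomology [KW]. Hall algebra presentations are given in [F, FR]. Full exceptional collections were known for special families:

- Grassmannians and quiver flag varieties [Kap, Cr], which include the smooth models for the trivial stability;
- thin dimension vectors, where X is toric [Kaw];
- configurations of points on a line [BFK, CT];
- quotients by groups of rank two, near the anticanonical stability [HLK];
- the 3-Kronecker moduli space of dimension vector (2,3) [MM].

For larger classes there were partial collections [BBFPR, P] and decompositions of the ambient stack [HL, BPT]. For example, [P] notes that a full collection on the 3-Kronecker space of dimension vector (3,4) should have 68 terms. Our theorem provides one. We do not claim that our collections are strong or consist of sheaves, so Schofield's tilting conjecture is not settled here.

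**Method.** Section 2 attaches an infinite exceptional collection to the solutions of an equation with a parameter θ. Sections 3–5 show that this collection is a single-valued function of θ. Section 6 descends it to [V/G]. In Section 7, a finite cluster of solutions separates from the rest as θ→−∞·χ, and we identify its span with D^b(X).

The equation is a Gaussian deformation of the vacuum equation of two-dimensional gauge theory [NS]. Mutating along the motion of critical values is an idea of Cecotti–Vafa, Dubrovin [Du] and Kontsevich. See [Fan] for a recent use with symmetric toric Fano varieties. The proof below does not use mirror symmetry.

The *span* of a set of objects is the thick subcategory they generate. Exceptional objects are taken up to shift. The letters c and C denote positive constants.

## 2. Vacua and transport

Let M be a lattice with a Euclidean inner product, extended bilinearly to M_ℂ. Write γ(σ)=(γ,σ). Fix β_1,…,β_n∈M and a finite set Γ⊂M containing them, such that

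Ω_0={ξ∈M_ℝ : γ(ξ)>0 for all γ∈Γ}

is nonempty. Fix ξ_0∈Ω_0. Also fix an open convex cone containing Ω_0, and let 𝒟 be the set of θ∈M_ℂ whose real part lies in that cone.

### 2.1 Vacua

A *vacuum* over θ∈M_ℂ is a point σ∈M_ℂ with all β_i(σ)≠0 and

$$\sigma+\sum_i\beta_i\log\beta_i(\sigma)\in\theta+2\pi iM. \tag{1}$$

Its *value* is Φ(σ)=½(σ,σ)+∑β_i(σ). We call Re Φ its *height* and Im Φ its *phase*. Differentiating (1) gives

$$d\Phi=(\sigma,d\theta). \tag{2}$$

With λ=Re σ and ℓ_i=−log|β_i(σ)|, the real part of (1) is

$$\lambda=\operatorname{Re}\theta+\sum_i\ell_i\beta_i. \tag{3}$$

**Lemma 2.1.** *We have*

$$|\lambda|+\sum_i|\ell_i|\le C\big(|\operatorname{Re}\theta|+\log(2+|\sigma|)\big). \tag{4}$$

*For a suitable C_0, the* depth *r=(C_0(1+|θ|²)−Re Φ)^{1/2} is comparable to 1+|θ|+|σ|, and |dr|≤C|dθ|. Over each θ there are finitely many vacua of bounded depth. Counted with multiplicity, they vary continuously with θ.*

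*Proof.* Pair (3) with λ. The term |ℓ_iβ_i(λ)| is at most 1 if |β_i(σ)|≤1, and at most C|λ|log(2+|σ|) otherwise. This bounds λ. Since ℓ_i≥−C log(2+|σ|), pairing (3) with ξ_0 bounds the ℓ_i.

Now Re Φ=|λ|²−½|σ|²+∑β_i(λ). Together with (4) and (2), this gives the assertions about r.

By (4), the map (θ,σ)↦(θ,Re Φ) is proper on the manifold of solutions of (1). So Re Φ attains a maximum on every irreducible component of a fibre over θ. It is then constant there, so the component is compact and hence a point. The projection to θ is therefore locally a finite branched covering. ∎

In particular, S_0={(θ,Φ(σ))} is a closed analytic hypersurface in M_ℂ×ℂ. By (2), two different branches of Φ have nonconstant difference. Thus over a *generic* θ, meaning one outside countably many real analytic hypersurfaces, the vacua are simple and have distinct phases. Paths are tacitly perturbed to be piecewise linear, to have generic endpoints, and to avoid collisions of values.

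### 2.2 Large parameters

Let L be a large real number. A quantity is *moderate* if it is bounded by a fixed power of L. A statement about moderate quantities is asserted for every fixed power, once L is large enough.

A *tropical solution* over ξ∈M_ℝ is a solution of

$$\lambda'=\xi+\sum_i\ell_i'\beta_i,\qquad \ell_i'\ge0,\qquad \ell_i'\,\beta_i(\lambda')=0.$$

Suppose L→∞, Re θ/L→ξ, and σ is moderate. By (3) and (4), a subsequence of (λ/L,ℓ_i/L) converges to a tropical solution over ξ.

Call γ∈M *positive on* U⊂M_ℝ if γ(λ′)>0 for all tropical solutions over points of U. In that case, for every compact K⊂U,

$$\operatorname{Re}\gamma(\sigma)\ge cL\quad\text{for all moderate vacua with }\operatorname{Re}\theta\in LK. \tag{5}$$

**Lemma 2.2.** *On the set of moderate ζ with all Re β_i(ζ)≥cL there is a holomorphic function Ψ, real for real ζ, with*

$$\nabla\Psi=\zeta+O(\log L),\qquad D^2\Psi=1+O(L^{-1}),\qquad D^3\Psi=O(L^{-2}).$$

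*For θ in this set, the moderate vacua are the points ∇Ψ(θ+2πiν), with* labels *ν∈M. Their values are Ψ(θ+2πiν).*

*Proof.* With principal logarithms, σ↦ζ−∑β_i Log β_i(σ) is a contraction of the ball of radius √L about ζ. Let σ(ζ) be its fixed point and put Ψ=Φ(σ(ζ)). Then ∇Ψ=σ by (2), and D²Ψ=(1+∑β_i⊗β_i/β_i(σ))^{-1}. This gives the estimates.

For any moderate vacuum, (3) gives

|λ−Re θ|²=∑ℓ_i(β_i(λ)−β_i(Re θ)).

The terms with ℓ_i>0 are negative, so |λ−Re θ|=O(log L). Hence all Re β_i(σ)>0. On this convex set the map σ↦σ+∑β_i Log β_i(σ) is injective, because its derivative has positive definite real part. ∎

The same computation shows that if all β_i(ξ)>0, the only tropical solution over ξ is λ′=ξ.

### 2.3 Transport

A *weighted category* is a dg-enhanced triangulated category with finite-dimensional Hom^• and an action F↦F(ν) of M, satisfying two conditions. It is spanned by the twists of an exceptional object 𝒪, and RHom(𝒪(ν),𝒪(ν′))=0 unless ν′−ν∈ℕΓ.

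Attach the terms of a finite exceptional sequence to points of ℂ in order of increasing phase. Move the points without collisions. When two points exchange their phase order, the higher one keeps its object and the other object is mutated through it. This is the usual braid group action [Bo]. We call it *transport*. Two properties follow from the definition.

**(T1)** An exchange preserves the span of the objects above any given height. When the heights are distinct, these spans and the phase order determine the objects, as successive orthogonal complements.

**(T2)** If phases cross a possibly moving threshold only from below, then the span of the objects with phase above the threshold can only grow.

Transport also makes sense for collections indexed by all vacua over θ. Transport just the vacua of initial depth at most R. After a path of length l, the omitted vacua have depth greater than R−Cl. An object is only mutated through objects of smaller depth. So the objects of depth at most R−Cl do not change when R is increased. This defines transport in general, and gives:

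**(T3)** An object of depth at most R at one end of a path of length l is determined by, and lies in the span of, the objects of depth at most R+Cl at the other end.

We may therefore argue as if the collections were finite, provided our hypotheses hold up to a large enough moderate depth.

The *standard region* consists of the moderate θ with Re θ/L in a fixed compact subset of Ω_0. There, attach 𝒪(ν) to the vacuum with label ν. By Lemma 2.2, the phase increases strictly when an element of Γ is added to the label. So this is an exceptional collection, and transport inside the standard region only exchanges orthogonal objects.

By (T3), these line bundles determine a full exceptional collection (E_σ) at the end of any path coming from infinity along ℝ_+ξ_0. Wherever it is independent of the path, translating the path gives

$$E_\sigma(\theta-2\pi i\gamma)=E_\sigma(\theta)(\gamma)\qquad(\gamma\in M). \tag{6}$$

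Let U⊂M_ℝ be an open convex set meeting Ω_0. Call U *good* if the following holds for every compact convex K⊂U and all large L. Transport of moderate objects from the standard region, along paths of moderate length in 𝒟∩{Re θ∈LK}, is independent of the path.

**Lemma 2.3.** *Let res:𝒞→𝒞′ be a conservative exact functor of weighted categories that preserves 𝒪 and twists. Let Γ′⊂Γ consist of elements positive on U. Suppose the cone of*

RHom(F,F′)→RHom(res F,res F′)

*is always an iterated extension of shifts of RHom((res F)(γ),res F′) with 0≠γ∈ℕΓ′.*

*If U is good for 𝒞′, then it is good for 𝒞. Moreover, on moderate objects res commutes with transport and is fully faithful between objects whose phases differ by at most 1. Each moderate transported object of 𝒞′ has a unique lift to 𝒞.*

*Proof.* Write E′_σ for the objects of 𝒞′. We claim that for 0≠γ∈ℕΓ′,

$$\operatorname{RHom}(E'_\sigma(\gamma),E'_{\sigma'})=0\quad\text{if }\operatorname{Im}\Phi(\sigma')\le\operatorname{Im}\Phi(\sigma)+1. \tag{7}$$

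By (T3), E′_σ and E′_{σ′} are built from line bundles of moderate weight. So (7) is automatic once γ(ξ_0) exceeds a moderate bound.

For the remaining γ, use (6) to regard E′_σ(γ) as the object of σ over θ−2πiγ. Move the parameter straight to θ. By (2) and (5), all phases increase at rate at least cL. By (T2), E′_σ(γ) lies in the span of the objects over θ with phase greater than Im Φ(σ)+1. This proves (7).

It follows that res is fully faithful on lifts of objects whose phases differ by at most 1. So it commutes with every mutation along the path. Taking σ′=σ, the identity of E′_σ lifts to a map between any two lifts. This map is an isomorphism because res is conservative. ∎

We use the lemma in the following situation. Let B=B′⋉N be a connected solvable group with N unipotent. Let Y be a representation of B and Y′⊂Y a B′-subrepresentation. Assume that the weights of Y and the roots of B lie in Γ. Then pullback D^b[Y/B]→D^b[Y′/B′] has the required form, where Γ′ consists of the weights of Y/Y′ and of Lie N.

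To see this, filter by the degree in the Chevalley–Eilenberg complex of Lie N and by powers of the ideal of Y′. Only finitely many pieces contribute. The functor is conservative because every nonempty support contains the origin.

## 3. An extension theorem

### 3.1 From collections to local systems

Let Ĉ be the category of perfect modules over the trivial extension 𝒞⊕𝒞^*[−2] of a weighted category 𝒞. The natural functor 𝒞→Ĉ has a left inverse, and

RHom_Ĉ(E,F)=RHom(E,F)⊕RHom(F,E)^*[−2].

An exceptional object E becomes 2-spherical in Ĉ, so it has a spherical twist tw_E [ST, Se]. We regard these twists, and the dg autoequivalences of 𝒞, as elements of the group 𝔊 of permutations of the isomorphism classes of Ĉ.

For an exceptional pair (E,F), the object tw_E F is the left mutation of F. So mutation corresponds to conjugation of twists, and it preserves their ordered product.

The element tw_E∈𝔊 determines E up to shift. Indeed, if tw_F=tw_E, then the natural map E→tw_F E≅E[−1] vanishes. So E is a summand of a sum of shifts of F, first in Ĉ and then in 𝒞.

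Suppose a collection is independent of the path over an open set of parameters, above some fixed height. Cut each w-plane along the horizontal rays running to the left from the values Φ(σ), and glue across each cut by tw_{E_σ}. The product rule makes this consistent where cuts pass each other.

We obtain a 𝔊-local system on the complement of S_0, at first away from the parameters where values collide. It extends over those parameters, because their meridians can be drawn at Re w≫0, where there are no cuts. Its holonomy around Φ(σ), approached horizontally from the right, is tw_{E_σ}.

Conversely, these holonomies of any local system change by the same conjugation rule. So a local system of this kind forces transport to be independent of the path.

### 3.2 Extending local systems

We use the following consequence of stratified Morse theory [GM, Part II, Chapters 3–4]. Let S be an analytic subset of a complex manifold, with a Whitney stratification. Let f be a stratified Morse function whose Levi form has at least three positive eigenvalues. Then passing a critical value changes {f≥c}∖S by a 2-connected inclusion.

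Indeed, at a critical point on a stratum of codimension k, the tangential index of −f is at least 3−k. The normal Morse data of the complement of S are (k−1)-connected, by the local Lefschetz theorem. The Morse data are the product of the two.

**Lemma 3.1.** *Let Y⊂ℂ³×ℂ^m be open and S⊂Y a closed analytic hypersurface. Let φ and ψ be smooth functions on Y that are plurisubharmonic on the slices ℂ³×{v}. Suppose {φ≥0, ψ≤2} is compact. Then for every local system on {ψ>0}∖S, its restriction to {φ>1, ψ>2}∖S extends to {φ>1}∖S.*

*Proof.* Choose (a,b)∈(0,½)² so that b is a regular value of φ, and (a,b) is a regular value of (ψ,φ), on every stratum. For small η, all (a′,b) with |a′−a|≤2η are also regular values. Choose δ>0 with δφ<η/2 on the given compact set.

On {φ≥b}, let f be a regularized maximum of ψ−a and δ(φ−½), with very small smoothing width. The band {0≤f≤η} is compact. Near φ=b we have f=ψ−a on this band, so there are no critical points on the boundary.

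Perturb f slightly to make it Morse and strictly plurisubharmonic on the slices in the band. Inside {φ≥b} we then have

{ψ>2}⊂{f≥η}⊂{ψ>0} and {φ>1}⊂{f≥0}.

The inclusion {f≥η}∖S→{f≥0}∖S is 2-connected, so local systems extend across it. ∎

The next result is an analogue of Bochner's tube theorem. Let H⊂M_ℂ be a locally finite union of affine hyperplanes disjoint from 𝒟. Let 𝓛 be a 𝔊-local system on M_ℂ∖H, trivialized over 𝒟. Put S=S_0∪(H×ℂ).

**Proposition 3.2.** *Let Ω⊃Ω_0 be a connected open subset of M_ℝ whose convex hull contains 0. Suppose that for every compact K⊂Ω+iM_ℝ and all large L there is a local system on*

{θ∈LK, Re w>−L³}∖S

*that equals 𝓛 for Re w≫0 and is given by the line bundles over the standard region. Then transport in 𝒟 is independent of the path, at all depths.*

*Proof.* Write 0=∑a_jξ_j as a convex combination of points of Ω. Take a contractible loop in Ω through ξ_0 and all the ξ_j. For t∈[0,1], reparametrize it to spend nearly the fraction ta_j of its time at ξ_j and 1−t at ξ_0. Contract it to ξ_0 as t→0. These loops lie in a fixed compact subset of Ω, and their means are as close as we wish to (1−t)ξ_0.

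Approximate them by Fourier polynomials with coefficients polynomial in t. This gives a polynomial map F:ℂ²→M_ℂ with

F(z,0)=ξ_0, F(0,t)=(1−t)ξ_0, and Re F(z,t)∈Ω for |z|=1, t∈[0,1].

Fix a small ε, independent of L. Put θ=L(F(z,t)+v) with v∈M_ℂ, and pull S back to

Y={|z|<1+ε, 0<Re t<1+ε, |Im t|<ε, |v|<ε, Re w>−L³}.

All values in Y satisfy Re Φ<C_1L² and |Im Φ|<L⁴. The hypothesis and 𝓛 therefore give a local system off S wherever one of the functions

4(|z|−1+ε)/ε, 4(ε−Re t)/ε, Re w−C_1L², |Im w|−L⁴

is positive. Let ψ be a smooth convex function slightly smaller than their maximum.

Put g(t)=Re e^{−πt/ε}−c, where e^{−π(1+ε)/ε}<c<e^{−π/ε}. This function is harmonic and positive on [0,1]. It is negative on the sides |Im t|=ε and Re t=1+ε. Define

$$\varphi=\operatorname{Re}w+L^{5/2}\big(g(t)-2|v|^2/\varepsilon^2\big).$$

For large L, the set {φ≥0, ψ≤2} is compact in Y. Apply Lemma 3.1, with (z,t,w) as the slice coordinates, and restrict to z=0. We obtain a local system off S on

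t∈[ε/4,1], |v|<c′, Re w>−c′L^{5/2}.

It is given by the line bundles at t=ε/4, and it equals 𝓛 for Re w≫0.

Take two paths in 𝒟 that come from infinity along ℝ_+ξ_0 and end at the same point. For large L, both lift to this parameter set with the same endpoints. Their lengths from scale L are O(L). By (T3), a given final object involves only vacua of height at least −CL². So along both paths its twist is the same holonomy of our local system. The two objects therefore agree. ∎

## 4. Torus actions

Let T be the torus with character lattice M, acting on a vector space V with weights β_i. In this section Γ={β_i} and 𝒟=M_ℂ.

**Proposition 4.1.** *Suppose the β_i generate M and (β_i,β_j)≥0 for all i,j. Then transport in D^b[V/T] is independent of the path.*

*Proof.* In Steps 1 and 2 assume that the β_i form a basis of M. Put U_k={ξ : β_l(ξ)>0 for l≠k}. Each β_l with l≠k is positive on U_k, since β_l(λ′)≥β_l(ξ).

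*Step 1: U_k is good for D^b[𝔸¹/T], where 𝔸¹ has weight β=β_k.*

This category is a direct sum of blocks indexed by the cosets μ+ℤβ. Let Ψ_k be the function of Lemma 2.2 for the list with β omitted. Put

f(z)=e^z+Ψ_k(θ+2πiμ−zβ).

By (5), the moderate vacua correspond to the critical points of these functions, one function for each coset. The correspondence is σ=∇Ψ_k(θ+2πiμ−zβ), with e^z=β(σ) and Φ=f(z).

Fix a moderate bound for L, θ, μ and the vacua under consideration. Let R be a moderate odd multiple of π exceeding the tenth power of that bound. Since (β_l,β)≥0, the function f is defined on the rectangle

−R≤Re z≤3 log R, |Im z|≤R.

On it, f=e^z+bz²+o(|z|²+R), where b=(β,β)/2. On its boundary |f|≥cR². Indeed, e^z dominates on the right side and bz² dominates where Re z≤0. On the rest of the horizontal sides both terms have negative real part.

Thus f is a finite branched covering over |w|<2R. Its fibre over R consists of the following simple points, by Rouché's theorem and the contraction principle:

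- one point near −√(R/b), which we label ∞;
- one point with Re z>0 near each line Im z=2πm in the rectangle, which we label m.

These labels vary continuously with θ. Join a critical value horizontally to Re w=R and then vertically to R. The monodromy around this path is a transposition of the labels, and it depends only on θ and the vacuum. At an exchange of phases, the lower transposition is conjugated by the higher one.

In the standard region, the vacuum with label μ−mβ has transposition (m ∞). To see this, deform Im θ until θ+2πi(μ−mβ) is real. No phases within the block are exchanged on the way. Then f is real and convex on Im z=2πm, and this line joins the sheets ∞ and m.

The exceptional objects of the block are the 𝒪(μ−mβ) and the cones of powers of the coordinate. Up to shift they correspond bijectively to transpositions, through their classes e_m−e_∞ and e_m−e_{m′}. The symmetrized Euler form is that of a root system of type A, so mutation corresponds to conjugation. Hence the transported object is the one given by the monodromy transposition, whatever the path.

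*Step 2: the case of a basis.*

By Lemma 2.3, each U_k is good for D^b[V/T]. Two different U_k intersect in Ω_0, and the convex hull of their union is M_ℝ. Apply §3.1 and Proposition 3.2 with H empty.

*Step 3: the general case.*

Let pr:ℤ^n→M send e_i to β_i, and let Λ be its kernel. Give ℤ^n the inner product (a,b)_ε=(pr a,pr b)+εa·b. Step 2 applies to it. Lift θ to the point θ̃ with (e_i,θ̃)_ε=β_i(θ). Since |θ̃|_ε≤|θ|, and likewise for ξ_0, the constants in Lemmas 2.1 and 2.2 are uniform for 0<ε≤1.

The vacua over θ̃ are the points θ̃−z with

e^{z_i}=β_i(θ−pr z)−εz_i.

Up to a function of θ alone, their values are

½(θ−pr z,θ−pr z)+∑e^{z_i}+½εz·z.

Fix a compact generic path starting in the standard region, and a bound on the depth. Then pr z and Re z are bounded, and z=O(ε^{−1/2}). By the implicit function theorem, for small ε these vacua correspond to pairs (σ,κ). Here σ is a vacuum over θ, and κ∈Λ with κ=O(ε^{−1/2}) records the branch of z. Up to the common function of θ, the value of (σ,κ) is

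$$\Phi(\sigma)-2\pi^2\varepsilon\,\kappa\cdot\kappa+O(\sqrt\varepsilon). \tag{8}$$

We claim that the objects of the (σ,κ) are the Λ-twists of a ℤ^n-graded lift Ẽ_σ of E_σ. This holds initially. We have

RHom(E_σ,E_{σ′})=⊕_{κ∈Λ} RHom(Ẽ_σ,Ẽ_{σ′}(κ)).

So different twists of one lift are mutually orthogonal. When σ and σ′ exchange phases, only finitely many differences κ−κ′ carry morphisms. For those differences and small ε, formula (8) shows that the heights of (σ,κ) and (σ′,κ′) are ordered as those of σ and σ′. The resulting mutations thus lift the mutation of E_σ and E_{σ′}.

The claim follows by induction along the path. Path independence now descends from Step 2. ∎

## 5. Quivers with flags

### 5.1 Reduction and notation

We may assume that X is nonempty, that all d_i>0, and hence that Q is connected. Our sign convention makes 𝒪(χ) ample on X.

We may also assume that every vertex is a source or a sink. Replace each vertex i by an arrow ι_i:i⁻→i⁺, with dimension d_i at both ends. Replace each arrow i→j by i⁻→j⁺. The locus where all ι_i are invertible has quotient stack [V/G].

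Take finitely many semi-invariants of equal weight whose nonvanishing loci cover V^{ss}. Multiplied by a large power of ∏det ι_i, they extend to the new representation space. Their nonvanishing loci are affine with free action, so they consist of stable points.

Since gcd(d_i)=1, we can perturb the new character, keeping these points stable, so that

$$\chi\cdot e\ne0\quad\text{for all dimension vectors }0<e<d. \tag{9}$$

The old moduli space is projective and open in the irreducible new one. So the two are equal. From now on Q is bipartite and (9) holds.

Let N=∑d_i. The weight lattice M of G is the sum-zero sublattice of ℤ^N. Number the basis vectors e_k vertex by vertex, sources first. The weights β_i of V have the form e_k−e_l, with k at a sink and l at a source. They generate M.

The positive roots are the e_k−e_l with k>l at the same vertex. Let B⊃T be the Borel subgroup with these roots, 𝔫 its nilradical, and W the Weyl group.

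Make the e_k orthogonal, with (e_k,e_k)=1 at sinks and (e_k,e_k)=τ at sources. Here τ>0 is a small constant, chosen in Lemma 5.1. This inner product is W-invariant and satisfies (β_i,β_j)≥0.

Let Γ consist of the β_i and the positive roots. Let 𝒟 be the set of θ with Re θ strictly dominant. We use the weighted category

𝒞=D^b[(V×𝔫)/B].

Equation (1) still involves only the β_i. In particular it is W-equivariant.

**Lemma 5.1.** *For small τ, there is a good set U_+ inside the dominant chamber containing a point whose W-average pairs negatively with every β_i.*

*Proof.* Use the coordinates x_k=(e_k,ξ), modulo a common translation. Put D=N²+2. Define U_+ by |x_k−k|<¼, except that for the first index k at each sink we allow −D<x_k<k+¼. Taking these exceptional coordinates equal to 1−D gives the required point.

Adding ℓ′(e_k−e_l) increases the sink coordinate x_k by ℓ′ and decreases the source coordinate x_l by τℓ′. In a tropical solution, a sink coordinate that moves ends equal to a source coordinate. So only the exceptional sink coordinates move, each by at most D+N. They remain smaller than the other coordinates at their vertex.

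If τN(D+N)<¼, the source coordinates also keep their order. Thus every positive root is positive on U_+. Apply Proposition 4.1 and Lemma 2.3 to 𝒞→D^b[V/T]. ∎

### 5.2 Crossing a wall of the Weyl chamber

We have [(V×𝔫)/B]=[(V×T^*(G/B))/G]. By Bezrukavnikov–Riche [BR, §§1.1, 1.3, 1.6], the extended affine braid group acts on 𝒞 by Fourier–Mukai functors.

Write t_ν for twisting by ν, and s for the reflection in a simple root α. The generators J_α fix 𝒪 and satisfy the braid relations. They commute with t_ν when α^∨(ν)=0, and

$$J_\alpha t_{s\nu}J_\alpha=t_\nu\quad\text{when }\alpha^\vee(\nu)=1. \tag{10}$$

Our J_α is the inverse of their generator, since their Borel subgroup has the negative roots.

Let 𝔫^α and B^α be the analogues of 𝔫 and B for the Levi subgroup with roots ±α. The functor J_α comes by base change from 𝒞_α=D^b[𝔫^α/B^α]. So it commutes with the restriction 𝒞→𝒞_α, and with tensoring by representations of that Levi subgroup.

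Fix a coset of ℤα. Let ⟨a,b⟩ be the span of its line bundles with a≤α^∨(ν)≤b. In both 𝒞 and 𝒞_α,

$$J_\alpha\langle-k,k\rangle=\langle-k,k\rangle,\qquad J_\alpha\langle-k,k-2\rangle=\langle2-k,k\rangle. \tag{11}$$

Indeed, J_α fixes 𝒪, and by (10) it sends 𝒪(sν) to 𝒪(ν) when α^∨(ν)=1. Tensor these two statements with irreducible Levi representations and induct on k.

Let H be the union of the hyperplanes α^∨(θ)∈2πiℤ, over all roots α. The relations above are those of the Bernstein presentation of a product of braid groups of the cylinder [vdL]. They therefore define a (W⋉2πiM)-equivariant local system 𝓛 on M_ℂ∖H.

This local system is trivialized over each w𝒟, and translations act over 𝒟 as in (6). The transition from s𝒟 to 𝒟 across α^∨(θ)∈2πi(0,1) is J_α^{-1}. Relation (10) says that reflection and translation give the same transition across 2πi(−1,0).

Let U_α be the cone on which all β_i, and all positive roots other than α, take positive values. It is convex and s-invariant.

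**Lemma 5.2.** *U_α is good. The resulting collection and its reflection match across Re α(θ)=0 under the transitions of 𝓛.*

*Proof.* First work in 𝒞_α, one coset of ℤα at a time. The vacua are labelled as in Lemma 2.2. Put u=α^∨(θ+2πiν). The values in the coset are p(u), where p is even and p″=(α,α)/4+O(L^{-1}).

Integrating p″ over the parallelogram with vertices ±u, ±u′ gives

$$p(u)-p(u')=q\,(u-u')(u+u'),\qquad \operatorname{Re}q>0. \tag{12}$$

Suppose Re α(θ)>0, u−u′∈iℝ_{>0}, and the two heights are equal. Then q(u+u′) is real. Both factors lie in the open right half-plane, so the product is positive. Thus u has the larger phase.

We claim that the objects above any height span the same category as the line bundles with their labels. This holds initially. By (T1), it only needs checking when heights become equal. Modulo the higher objects, the transported objects and the line bundles at that height are exceptional sequences in the same order, by the previous paragraph. They also have the same filtration by the previous height order. So they agree by (T1), and the claim persists.

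By (T1) again, U_α is good for 𝒞_α. The elements of Γ∖{α} are positive on U_α, so U_α is good for 𝒞 by Lemma 2.3.

Now let α^∨(θ)=2πib with 0<b<1. By (12), heights decrease as |α^∨(ν)+b| increases. So the height filtration in 𝒞_α consists of the categories ⟨−k,k−2⟩ and ⟨−k,k⟩. Over sθ it consists of the ⟨2−k,k⟩ and ⟨−k,k⟩.

By (11) and (T1), the collection J_α^{-1}E_{sσ}(sθ) continues across the wall as E_σ(θ) in 𝒞_α. The last two assertions of Lemma 2.3 lift this identity to 𝒞. The other parts of the wall follow by translation. ∎

**Proposition 5.3.** *Transport in 𝒞 along paths in 𝒟 is independent of the path.*

*Proof.* Let Ω be the union of the W-translates of U_+ and of all U_α, together with Ω_0. It is connected. Distinct pieces overlap only inside translates of Ω_0, where the collections consist of line bundles. By Lemmas 5.1 and 5.2, the construction of §3.1 gives the local system required in Proposition 3.2.

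The convex hull of Ω contains the cone {all β_i>0}. By Lemma 5.1 it also contains a point of the opposite cone. So it contains 0, and Proposition 3.2 applies. ∎

## 6. Descent to G

Let i:[V/B]→[(V×𝔫)/B] and p:[V/B]→[V/G] be the natural maps. Let ρ be half the sum of the positive roots. Since gcd(d_i)=1, there is ρ′∈M such that ρ′−ρ is W-invariant. Define

$$\Xi F=i_*\big((p^*F)(\rho')\big),\qquad \Theta E=p_*\big((i^*E)(2\rho-\rho')\big),\qquad \Pi=\Xi\Theta.$$

The relative canonical bundle of p and the determinant of the normal bundle of i both equal 𝒪(2ρ). So Θ is both left and right adjoint to Ξ, up to shifts. Hence, up to shifts,

$$\operatorname{RHom}(\Theta E,\Theta F)\cong\operatorname{RHom}(E,\Pi F)\cong\operatorname{RHom}(\Pi E,F). \tag{13}$$

Let θ_0∈M_ℝ^W be the point with β_i(θ_0)=1 for all i. Call ν(θ_0) the *degree* of ν. The bundles on [V/G] given by irreducible representations form an exceptional collection when ordered by degree.

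By Borel–Weil–Bott, Θ𝒪(ν) is zero if ν is singular, and is otherwise a shift of one of these bundles. The Koszul resolution for i then shows that Π𝒪(ν) is built from line bundles with weights in the convex hull of Wν.

Consider subcategories 𝒜⊂𝒞 spanned by finite exceptional collections. Write 𝒜_G for the span of Θ𝒜. Call 𝒜 *symmetric* if Π𝒜⊂𝒜 and 𝒜_G has a finite full exceptional collection, possibly empty.

By (13), orthogonals of Π-stable subcategories are Π-stable. Also, a semiorthogonal decomposition into Π-stable pieces gives a semiorthogonal decomposition of their images. It follows that the span of a semiorthogonal sequence of symmetric subcategories is symmetric. Mutating one symmetric subcategory through another also gives a symmetric subcategory, since the images before and after are equivalent to the same quotient.

**Proposition 6.1.** *Let θ∈M_ℂ^W. Let A be a finite set of vacua over θ. Suppose A contains every vacuum that has the same phase as a member of A and at least its height. For generic θ′∈𝒟 near θ, the objects of the vacua near A span a symmetric subcategory.*

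*Proof.* By Proposition 5.3 we may choose the path. Take a small strictly dominant ξ. Go from L(θ_0+ξ) to Lθ_0, then along the ray to L_1θ_0, and then inside M_ℂ^W to θ. Here L≫L_1≫0. Perturb the last two parts generically inside M_ℂ^W. Then shift the path by a much smaller amount into 𝒟. The hypothesis on A makes the final span insensitive to these perturbations.

*Step 1: finitely many labels suffice.* Put h_ν(L)=Ψ(Lθ_0)−Re Ψ(Lθ_0+2πiν). Since Ψ is real on real points, Lemma 2.2 gives

h_ν=2π²|ν|²(1+O(L^{-1})) and |dh_ν/dL|≤Ch_ν/L².

At L_1θ_0, only vacua with h_ν=O(L_1²) affect the final objects, by (T3). Mutation only passes through vacua with smaller h_ν, and ∫L^{-2}dL converges. So it suffices to transport the labels in a ball |ν|≤R, with R independent of L. Fix this ball, then take ξ small and L large.

*Step 2: the collection near Lθ_0.* Call a subset I of the ball *saturated* if it is W-stable and contains every weight of smaller norm than one of its elements. We claim that the objects with labels in I span ⟨I⟩, the span of the corresponding line bundles.

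On the first part of the path, Lemma 2.2 shows that only labels of equal degree exchange phases. It also shows that an object is only mutated through labels of smaller or equal norm. So it suffices to prove the following. In a fixed degree, and modulo line bundles of smaller norm, two different W-orbits of equal norm are mutually orthogonal.

Let ν be dominant. A different weight μ of the same degree with RHom(𝒪(ν),𝒪(μ))≠0 differs from ν by a sum of positive roots. So |μ|>|ν|. Thus 𝒪(ν) has no morphisms to the other orbits in the quotient.

By (11), the J_α act on this quotient and preserve the span of each orbit. Moreover J_α^{-1}𝒪(μ)≅𝒪(sμ) there, up to shift, when α^∨(μ)>0. Applying these functors extends the vanishing from ν to all of Wν. This proves the claim.

*Step 3: blocks.* Along the generic path in M_ℂ^W, group the vacua with identically equal values into *blocks*. Different blocks do not collide. After the shift into 𝒟 they become arbitrarily small clusters. So the braid consists of mutations of whole blocks and mutations inside blocks. If different blocks have equal phases, separate them slightly in the phase direction. By (T1) and the hypothesis on A, this changes none of the spans in question.

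Near Lθ_0, each block is a union of W-orbits of one norm. List the blocks by decreasing height. Their initial unions I_1⊂I_2⊂⋯ are saturated. Each ⟨I_j⟩ is Π-stable, and ⟨I_j⟩_G is spanned by finitely many of the exceptional bundles on [V/G].

By Step 2, the span of the j-th block is an intersection of orthogonals of the earlier blocks inside ⟨I_j⟩. By induction it is Π-stable. Its image is equivalent to ⟨I_j⟩_G/⟨I_{j−1}⟩_G. This is the quotient of an exceptional collection by a subcollection, so it has a full exceptional collection.

Thus all blocks are symmetric, and they remain so under transport. The vacua near A form a union of blocks. ∎

## 7. Proof of the theorem

We use two standard results.

**Quantization** [T, HL]. Suppose F∈D^b[V/G] is built from representations with weights of norm at most R. Then restriction RΓ([V/G],F(mχ))→RΓ(X,F(mχ)) is an isomorphism for m≥C(R+1).

**Generation** [O]. Any dim X+1 consecutive powers of a very ample line bundle span D^b(X).

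### 7.1 The small vacua

Consider the parameters θ=−(L+2πit)χ with t∈ℝ. Their vacua are periodic in t with period 1.

There are finitely many tropical solutions λ′ over −χ, since each is the projection of −χ to an intersection of hyperplanes β_i^⊥. They satisfy −χ(λ′)=|λ′|².

If λ′=0, then χ=∑ℓ′_iβ_i, and the weights with ℓ′_i>0 span M_ℝ. Otherwise they would form a disconnected graph on {1,…,N}. Then χ would sum to zero on a component, contradicting (9).

By §2.2, every moderate vacuum is therefore of one of two kinds:

- *small*, meaning |σ|≤e^{−2√L};
- *large*, meaning −Re χ(σ)≥cL.

By continuity the kind does not change with t. Equation (2) reads

$$d\Phi=-\chi(\sigma)\,(dL+2\pi i\,dt). \tag{14}$$

So the phases of large vacua increase with t at rate at least cL.

Let L∈[L_0,L_0+1] with L_0 large, and put δ=e^{−√L_0}. Small vacua have |Φ|<δ/2.

**Lemma 7.1.** *We can choose L and t_0∈[0,1] so that all large vacua with |σ|≤L³ satisfy |Φ|>2δ for every t, and |Im Φ|>δ for t=t_0.*

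*Proof.* By periodicity take t∈[0,1]. Write (1) with principal logarithms and right side θ+2πiν. Only polynomially many ν occur.

For each ν, consider the solutions (L,t,σ) with −Re χ(σ)≥1 and |Φ|≤2δ. These sets form a definable family in the o-minimal structure ℝ_{an,exp} [DM], with real parameters ν, δ and L_0.

By definable choice and monotonicity, the projection to the L-axis is a union of a uniformly bounded number of points and intervals. Over each interval there is a C¹ section on which Re Φ and Im Φ are monotone. By (14), |dΦ/dL|≥1 on such a section. So each interval has length O(δ).

The total measure of the excluded L therefore tends to zero. Fix an L that is not excluded. The same argument, using d Im Φ/dt≥1, gives t_0. ∎

Shift these parameters by a tiny generic amount into 𝒟, preserving the inequalities. At t=t_0, let 𝒜 be the span of the objects of the small vacua. By Proposition 6.1, 𝒜 is symmetric. So 𝒜_G has a full exceptional collection. We now show that restriction

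$$\mathcal A_G\longrightarrow D^b(X)$$

is an equivalence. By Proposition 5.3 and (6), the collection at time t_0+m is the collection at time t_0 twisted by mχ.

### 7.2 The other objects vanish on X

Let E be a moderate object at time t_0 with phase greater than δ. Apply (T2) to the threshold δ+c′L(t−t_0), with c′ small. It shows that for moderate m>0, the object E(−mχ) lies in the span of the objects at time t_0 with phase greater than c′Lm.

By (T3), Ξ𝒪 lies in the span of the objects of depth O(L). Their phases are O(L²). So for all moderate m≥L²,

RHom(E(−mχ),Ξ𝒪)=0, that is, RΓ([V/G],(ΘE)^∨(mχ))=0.

The object ΘE is built from representations of moderate weight. By quantization, the same vanishing holds on X for all sufficiently large moderate m. By generation, ΘE|_X=0.

If E has phase less than −δ, move backwards in t. This gives RHom(Ξ𝒪,E(mχ))=0, and again ΘE|_X=0.

### 7.3 The image spans

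Finitely many line bundles 𝒪(jχ), independent of L, span D^b(X). Each is the restriction of Θ𝒪(jχ+ρ′−2ρ). By (T3), the line bundle 𝒪(jχ+ρ′−2ρ) lies in the span of the objects of depth O(L). By Lemma 7.1 and §7.2, those outside 𝒜 contribute nothing on X. So the image of 𝒜_G spans D^b(X).

### 7.4 Full faithfulness

Let m=⌈L²⌉ and transport from t_0 to t_0+m. Only vacua of depth O(L²) are needed. By Lemma 7.1, no large vacuum among them enters the disc containing the small values. So the small vacua move as one block. Large vacua pass this block only in the direction of increasing phase.

If the passing vacuum is lower than the block, the span of the block is unchanged. If it is higher, the block is mutated through its object. In both cases the old block lies in the span of the new block and the objects of larger phase, and its projection to the new block is an equivalence.

Twisting back by −mχ, we obtain for every A∈𝒜 a triangle

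$$K\longrightarrow A(-m\chi)\longrightarrow A_m.$$

Here K lies in the span of moderate objects of phase greater than δ, and A↦A_m is an autoequivalence of 𝒜.

Let A′∈𝒜. Since ΠA′∈𝒜, formula (13) gives RHom(ΘK,ΘA′)=0. Also ΘK|_X=0 by §7.2. The objects ΘA and ΘA′ are built from representations of weight O(L), so quantization applies with this m. Hence

$$\begin{aligned}
\operatorname{RHom}_{[V/G]}(\Theta A_m,\Theta A')
&\cong\operatorname{RHom}_{[V/G]}(\Theta A(-m\chi),\Theta A')\\
&\cong\operatorname{RHom}_X(\Theta A(-m\chi),\Theta A')\\
&\cong\operatorname{RHom}_X(\Theta A_m,\Theta A').
\end{aligned}$$

The composite is the restriction map. Every object of 𝒜 has the form A_m, so restriction is fully faithful on 𝒜_G.

The image of the exceptional collection of 𝒜_G is therefore an exceptional collection in D^b(X). By §7.3 it is full. ∎
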